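\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Rch}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}{\langle\xi\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{Identifying reachable states of the heat equation\\ inside and outside convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the reachable space of the heat equation with boundary $L^2$-controls, in any dimension, on convex polytopes, on smooth convex bodies with positive curvature, and outside the latter. In each case the control cost is equivalent to a quadratic expression in the derivatives of the state on the real domain. Outside a convex body, this is the expression found by Aikawa, Hayashi and Saitoh on the half-line, with a curvature factor.
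\end{abstract}

\section{Introduction}

A basic problem in control theory is to describe the states to which a system can be driven. For the heat equation on a domain $\Omega\subset\R^d$,
\begin{equation}\label{HE}
\partial_tu=\Delta u\ \text{ in }(0,T)\times\Omega,\qquad u=g\ \text{ on }\Sigma_T=(0,T)\times\partial\Omega,\qquad u(0)=0,\tag{HE}
\end{equation}
these states form the reachable space $\Rch_T(\Omega)=\{u(T):g\in L^2(\Sigma_T)\}$. It is a Hilbert space when $\|f\|$ is defined as the least norm of a control producing $f$. For bounded $\Omega$ it does not depend on $T$, and we write $\Rch(\Omega)=\Rch_1(\Omega)$.

In dimension one the problem is solved. On the half-line, Aikawa, Hayashi and Saitoh \cite{AHS} related the reachable states to the Bergman space of the sector $S=\{x+iy:|y|<x\}$, and showed that its norm can be computed without leaving the real axis:
\begin{equation}\label{AHS}
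\int_S|f|^2dA=\sum_{n=0}^\infty c_n\int_0^\infty x^{2n+1}|f^{(n)}(x)|^2dx,\qquad c_n=\frac{2^n}{(2n+1)!}.\tag{AHS}
\end{equation}
On an interval, the problem was raised by Fattorini and Russell \cite{FR}. After the progress made in \cite{MRR,DE,HKT}, Orsoni \cite{O} identified the reachable space with a sum of two Bergman spaces on sectors (see also \cite{KNT,LG}). Hartmann and Orsoni \cite{HO} then proved that it is the Bergman space of the square $D$ having the interval as a diagonal. The cost of the controls in small time is studied in \cite{G}. In \cite{HO2}, Hartmann and Orsoni ask whether membership in $A^2(D)$ can be read from derivatives on the interval alone. They show that the natural analogue of \eqref{AHS} fails, and they prove an identity which uses both diagonals.

In dimension $d\ge2$ the published results are inclusions. Sufficient conditions in terms of eigenfunction expansions can be found in \cite{FCZ}. Put $\delta(x)=\dist(x,\R^d\setminus\Omega)$ and
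$$
\E_\Lambda(\Omega)=\{x+iy\in\C^d:\ x\in\Omega,\ |y|<\Lambda\delta(x)\},\qquad \E(\Omega)=\E_1(\Omega).
$$
Strohmaier and Waters \cite{SW} proved that $\Rch(\Omega)\subset\Hol(\E(\Omega))$ for bounded Lipschitz domains. They also proved that, for a ball, every function holomorphic near the closure of $\E(\Omega)$ is reachable. Ervedoza and Tendani-Soler \cite{ETS} extended the result for the ball to equations with lower order terms. The characterization of $\Rch(\Omega)$ is stated as an open problem in \cite{SW}, and \cite{ETS} singles out the role of the geometry of $\Omega$ as an important challenge.

\medskip

In this paper we give exact descriptions in every dimension, for domains which need not have any symmetry. We start from the fact that the weights $w_n=c_nx^{2n+1}$ of \eqref{AHS} satisfy $w_n''=2w_{n-1}$. This makes the series telescope when it is differentiated along the heat flow. The computation uses neither complex analysis nor the dimension. It only requires the distance to the boundary to be smooth, which is the case outside a smooth convex set.

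We will need some terminology. For $d\ge2$, an \emph{ovaloid} is a bounded open convex set whose boundary is $\mathcal C^\infty$ and has positive principal curvatures. We call a domain \emph{concave} if it is an open half-space or the complement of the closure of an ovaloid. For such a domain, let $\kappa_j$ be the principal curvatures of the boundary at the point nearest to $x$, and set
\begin{equation}\label{N}
N(f)^2=\sum_{n=0}^\infty c_n\int_\Omega\delta(x)^{2n+1}|\nabla^nf(x)|^2a(x)\,dx,\qquad a=\prod_{j=1}^{d-1}(1+\kappa_j\delta)^{-1/2},
\end{equation}
where $|\nabla^nf|^2=\sum_{j_1,\dots,j_n}|\partial_{j_1}\cdots\partial_{j_n}f|^2$. Thus $a=1$ on a half-space, and $a\simeq(1+\delta)^{(1-d)/2}$ outside an ovaloid. Let $\A(\Omega)=\{f\in\mathcal C^\infty(\Omega):N(f)<\infty\}$. We prove the following.

\begin{enumerate}
\item On a concave domain, $f$ is reachable in time $T$ if and only if $N(f)<\infty$ and $f$ has the Gaussian decay prescribed by $T$. The control is unique and its norm is comparable to $N(f)$ (Theorem \ref{ThmExt}).

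\item Among the open sets whose complement has an interior point, those with convex complement are the only ones on which the finiteness of the (AHS) series forces $f$ to be the final value of a solution of the heat equation (Proposition \ref{PropIff}). This explains the failure on the interval found in \cite{HO2}.

\item If a bounded Lipschitz domain is a finite intersection of concave domains $\Omega_j$, for instance a convex polytope with or without ovaloid holes, then $\Rch(\Omega)=\sum_j\A(\Omega_j)$ (Theorem \ref{ThmSum}). On every bounded convex domain, functions holomorphic near the closure of $\E_{9\sqrt{d+1}}(\Omega)$ are reachable (Theorem \ref{ThmHol}).

\item On convex polytopes and ovaloids, the reachable space is described by an explicit measure on $\C^d$ built from the support function.
\end{enumerate}

To state the last item, suppose $0\in\Omega$ and write $h(\eta)=\sup_{x\in\Omega}x\cdot\eta$ and $\jap=\sqrt{1+|\xi|^2}$. For a polytope, let $m$ be the counting measure on the outer unit normals of the facets, and let $\gamma=1$. For an ovaloid, let $m$ be the surface measure of $\Sph^{d-1}$, and let $\gamma=(d+1)/2$. Define the measure $\mu$ on $\C^d$ by
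\begin{equation}\label{mu}
\int\Phi\,d\mu=\int_{\Sph^{d-1}}\int_{\R^d}\Phi\big(\jap\theta+i\xi\big)\,\jap^{\gamma}e^{-2\jap h(\theta)}\,d\xi\,dm(\theta),
\end{equation}
and let $(P_k)$ be the polynomials obtained by orthonormalizing the monomials in $L^2(\mu)$. Our main result is the following.

\begin{thm*}
Let $\Omega\subset\R^d$ be a bounded convex polytope or an ovaloid, with $0\in\Omega$. For a function $f$ on $\Omega$, the following are equivalent:
\begin{enumerate}
\item[(i)] $f\in\Rch(\Omega)$;
\item[(ii)] $f(x)=\int e^{\zeta\cdot x}F(\zeta)\,d\mu(\zeta)$ for some $F\in L^2(\mu)$;
\item[(iii)] $f$ is real analytic on $\Omega$ and $\sum_k|P_k(\partial)f(0)|^2<\infty$.
\end{enumerate}
Moreover $\|f\|_{\Rch(\Omega)}^2\simeq\min\|F\|^2_{L^2(\mu)}=\sum_k|P_k(\partial)f(0)|^2$.
\end{thm*}

The theorem covers in particular all cubes, simplices and ellipsoids. For $d=1$, together with \cite{HO}, condition (iii) decides from one diagonal whether a function belongs to $A^2(D)$, which is the question of \cite{HO2}. In that special case one could also get a test from the Riemann map of the square. Representations by exponentials on convex sets go back to the fundamental principle of Ehrenpreis \cite{E}. What is new in (ii) is the exact weight, with no loss in the domain or in the regularity of the control.

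We do not obtain an exact description for arbitrary domains. Convex bodies with degenerate curvature, other than polytopes, are covered only by Theorem \ref{ThmHol}, whose constant is not optimal. Also, our controls always act on the whole boundary.

Three ideas come from earlier work. Weighted sums of all derivatives were used as energies in one variable by Hayashi and Saitoh \cite{HS}. Solving the heat equation backwards by integrating in imaginary directions is the Wick rotation of \cite{SW}. Averaging a Parseval identity over a family of simple sets is the method of \cite{HO2}; our sets are half-spaces instead of disks.

\medskip

Section \ref{S2} treats concave domains and contains items 1 and 2. Section \ref{S3} is concerned with item 3, and the main theorem is proved in Section \ref{S4}.

As for notation, $\zeta\cdot z=\sum\zeta_jz_j$ and $z^2=z\cdot z$ are bilinear, $|z|$ is the Hermitian norm, and $B(z,r)$ is a ball of $\C^d$. The heat kernel is $G_t(x)=(4\pi t)^{-d/2}e^{-x^2/4t}$. We write $X\lesssim Y$ when $X\le CY$ with $C$ independent of the functions and points involved, and $X\simeq Y$ when also $Y\lesssim X$.

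\section{The Aikawa-Hayashi-Saitoh result in every dimension}\label{S2}

We begin with three standard facts, in which $\Omega$ is a bounded Lipschitz domain or a concave domain.

\medskip\noindent
(P) \emph{Potentials} \cite{FRi,B,HLM}. For $\psi\in L^2(\Sigma_T;\C^d)$, the function
$$
u(t,x)=\int_0^t\int_{\partial\Omega}\nabla G_{t-s}(x-y)\cdot\psi(s,y)\,dy\,ds
$$
has a parabolic nontangential maximal function with $\|u^*\|_{L^2(\Sigma_T)}\lesssim\|\psi\|$. It is the solution of \eqref{HE} whose control is its nontangential limit. Conversely, every solution of \eqref{HE} is of this form, in fact a double layer potential, with $\|\psi\|\lesssim\|g\|$. On a concave domain it is the usual solution by transposition, and for $g\in\mathcal C_c^\infty(\Sigma_T)$ it is smooth up to the boundary and rapidly decreasing with all its derivatives.

\medskip\noindent
(R) \emph{Restriction}. If $\Omega$ is bounded and contained in a concave domain $\Omega'$, then restriction maps $\Rch_T(\Omega')$ boundedly into $\Rch(\Omega)$. Indeed, the surface measure of $(0,T)\times\partial\Omega$ gives mass $O(r^{d+1})$ to parabolic balls of radius $r$. For a smooth control $g$ on $\partial\Omega'$, Carleson's lemma and (P) therefore give $\|u\|_{L^2((0,T)\times\partial\Omega)}\lesssim\|u^*\|\lesssim\|g\|$, and one concludes by density.

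\medskip\noindent
(N) \emph{Null controllability}. If $\Omega$ is bounded, and $u$ is continuous on $[t-\tau,t]\times\overline\Omega$ and solves the heat equation inside, then $\|u(t)\|_{\Rch(\Omega)}\le C_\tau\sup|u|$. To see this, extend $u(t-\tau)$ continuously to a ball containing $\overline\Omega$, steer this extension to zero from the boundary of the ball \cite{LR,FI}, and subtract. The independence of $\Rch_T(\Omega)$ from $T$ has the same origin \cite{Se}.

\medskip

Here is the result of this section.

\begin{thm}\label{ThmExt}
Let $\Omega$ be concave and $T>0$. A function $f\in\mathcal C^\infty(\Omega)$ belongs to $\Rch_T(\Omega)$ if and only if
\begin{equation}\label{decay}
N(f)<\infty\qquad\text{and}\qquad\limsup_{\delta(x)\to\infty}\frac{\log|f(x)|}{\delta(x)^2}\le-\frac1{4T}.
\end{equation}
The control $g$ is then unique, and $\|g\|_{L^2(\Sigma_T)}\simeq N(f)$. For a half-space, and for the exterior of a ball in $\R^3$, one has $\|g\|_{L^2(\Sigma_T)}=N(f)$.
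\end{thm}

For $\eps\ge0$ put
$$
\Omega_\eps=\{\delta>\eps\},\qquad w_n=c_n(\delta-\eps)^{2n+1}a,\qquad N_\eps(f)^2=\sum_{n\ge0}\int_{\Omega_\eps}w_n|\nabla^nf|^2 .
$$
The following identity will be used throughout the paper.

\begin{lem}\label{LemE}
Let $\Omega$ be concave. Then $V=\Delta a/a$ is bounded. Let $u$ be a smooth solution of the heat equation on $I\times\overline{\Omega_\eps}$ such that, for every $k$, the integral $\int_{\Omega_\eps}(1+\delta)^{2k+1}|\nabla^ku|^2a$ is bounded on the interval $I$. Then $E_M=\sum_{n\le M}\int_{\Omega_\eps}w_n|\nabla^nu|^2$ satisfies
\begin{equation}\label{energy}
\frac{dE_M}{dt}+2\int_{\Omega_\eps}w_M|\nabla^{M+1}u|^2=\int_{\partial\Omega_\eps}a|u|^2+\sum_{n\le M}\int_{\Omega_\eps}Vw_n|\nabla^nu|^2 .
\end{equation}
\end{lem}

\begin{proof}
For a half-space $V=0$. Outside an ovaloid, use $\nu=\nabla\delta\in\Sph^{d-1}$ and $\delta$ as coordinates, and let $R(\nu)$ be the positive definite matrix of the radii of curvature. Then $a^2=\det R/\det(R+\delta)$, and $D\nu=(R+\delta)^{-1}$ on $\nu^\perp$. So the first and second derivatives of $\log a$ are bounded, and so is $V$.

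Since $\Delta\delta=\sum_j\kappa_j/(1+\kappa_j\delta)$, we have $a\Delta\delta+2\nabla\delta\cdot\nabla a=0$. As $2n(2n+1)c_n=2c_{n-1}$, this gives
$$
\Delta w_n=2w_{n-1}+Vw_n,\qquad w_{-1}=0 .
$$
Now multiply $(\partial_t-\Delta)|\nabla^nu|^2=-2|\nabla^{n+1}u|^2$ by $w_n$ and apply Green's formula, which the hypothesis justifies at infinity. All the $w_n$ vanish on $\partial\Omega_\eps$, and only $w_0$ has a nonzero normal derivative there. We get
$$
\frac d{dt}\int w_n|\nabla^nu|^2=2\int w_{n-1}|\nabla^nu|^2-2\int w_n|\nabla^{n+1}u|^2+\int Vw_n|\nabla^nu|^2,
$$
with the additional term $\int_{\partial\Omega_\eps}a|u|^2$ when $n=0$. The sum over $n\le M$ telescopes.
\end{proof}

The last term on the left of \eqref{energy} has the right sign to bound $N(u(T))$ by the control. For the converse we must construct a solution backwards in time, and show that this term tends to zero. We introduce the local sums
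$$
Q_F(z,r)=\sum_{n\ge0}c_nr^{2n}|\nabla^nF(z)|^2,\qquad\text{so that}\qquad N(f)^2=\int_\Omega\delta(x)\,Q_f(x,\delta(x))\,a(x)\,dx .
$$
Let $b_n=(2n+1)!/(4^nn!^2)$, the Taylor coefficients of $(1-s)^{-3/2}$. With $m_n=|\nabla^nF(z)|(r/\sqrt2)^n/n!$, we have $Q_F(z,r)=\sum m_n^2/b_n$. In particular, the Taylor series at $z$ converges in $B(z,r/\sqrt2)$ when $Q_F(z,r)$ is finite.

\begin{lem}\label{LemQ}
If $F$ is holomorphic in $B(z,r/\sqrt2)$, $r'>0$ and $\sqrt2|z'-z|\le r-r'$, then
$$
|F(z')|^2\le Q_F(z',r')\le(r/r')^{3/2}Q_F(z,r).
$$
\end{lem}

\begin{proof}
The first inequality is the term $n=0$. Let $q=r'/r$, let $m_n'$ correspond to $(z',r')$, and put $\pi_{kn}=\binom kn q^n(1-q)^{k-n}$. Taylor's formula gives $m_n'\le\sum_{k\ge n}\pi_{kn}m_k$. Differentiating $(1-s)^{-3/2}$ $n$ times at $s=1-q$ gives $\sum_{k\ge n}\pi_{kn}b_k=q^{-3/2}b_n$. By the Cauchy-Schwarz inequality,
$$
(m_n')^2/b_n\le q^{-3/2}\sum_{k\ge n}\pi_{kn}m_k^2/b_k .
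$$
Sum over $n$ and use $\sum_{n\le k}\pi_{kn}=1$.
\end{proof}

In the next two statements, $\Omega$ is any open set whose complement $K$ is nonempty and convex. The weight $a$ is either $1$ or, for a concave domain, the weight in \eqref{N}. With $\nu(x)=\nabla\delta(x)$ and $h_K$ the support function of $K$, we have for $x\in\Omega$ and $r\ge0$
$$
\delta(x+r\nu(x))=\delta(x)+r,\qquad\delta(x)=\max_{|\nu|=1}\big(x\cdot\nu-h_K(\nu)\big),
$$
and the maximum is attained at $\nu(x)$.

\begin{lem}\label{LemHol}
If $N(f)<\infty$, then $f$ extends holomorphically to $\E(\Omega)$, and for every $\eps>0$,
$$
|f(x+iy)|\le C_\eps(1+\delta(x))^{d}N(f)\qquad\text{when }|y|\le\delta(x)-\eps .
$$
\end{lem}

\begin{proof}
On compact subsets of $\Omega$ we have $\|\nabla^nf\|_{L^2}\le C^{n+1}n!$, so $f$ is real analytic by Sobolev's inequality. For almost every $p\in\Omega$, the sum $Q_f(p,\delta(p))$ is finite, so the Taylor series at $p$ converges in $B(p,\delta(p)/\sqrt2)$. When two such balls meet, their intersection is convex and meets $\Omega$. Hence the series define a single holomorphic function on the union of the balls.

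Let $z=x+iy$ with $|y|\le\delta(x)-\eps$, and let $p_0=x+\delta(x)\nu(x)$. Then $\delta(p_0)=2\delta(x)$ and
$$
\sqrt2|z-p_0|\le\sqrt{4\delta(x)^2-2\eps\delta(x)}\le\delta(p_0)-\eps/2 .
$$
So $\sqrt2|z-p|\le\delta(p)-\eps/4$ for all real $p$ with $|p-p_0|<\eps/10$. Thus the balls cover $\E(\Omega)$, and Lemma \ref{LemQ} gives $|f(z)|^2\le(4\delta(p)/\eps)^{3/2}Q_f(p,\delta(p))$. It remains to average over $p$.
\end{proof}

\begin{prop}\label{PropBack}
If $N(f)<\infty$, there is a solution $U$ of the heat equation on $(-\infty,0)\times\Omega$ such that $U(t)\to f$ locally uniformly as $t\to0$.

If $\Omega$ is concave and $a$ is the weight in \eqref{N}, then $U$ has lateral boundary values $g$ in the sense of transposition, and for every $T>0$,
\begin{equation}\label{back}
N(U(-T))^2+\int_{-T}^0\int_{\partial\Omega}|g|^2\le e^{T\sup|V|}N(f)^2 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the construction.} For a unit vector $\nu$ and $\eps>0$, let $\Gamma$ be the $d$-dimensional contour
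$$
w=iy+\sigma\nu,\qquad\sigma=\sigma(y)=\sqrt{|y|^2+\eps^2}-\eps,\qquad y\in\R^d .
$$
On $\Gamma$ we have $|y|\le\sigma+\eps$ and $\Re w^2=-2\eps\sigma$. The holomorphic volume form $dw$ satisfies $|dw|\le\sqrt2\,dy$. Put $k_t(w)=i^{-d}(4\pi t)^{-d/2}e^{w^2/4t}$. Since $\eps\sigma\gtrsim\min(|y|^2,\eps|y|)$, for every $j$ and $T$ we have
\begin{equation}\label{kernel}
\sup_{0<t\le T}\int_{\R^d}|k_t(w)|(1+\sigma)^j\,dy<\infty,
\end{equation}
and the contribution of any region $|y|\ge c>0$ tends to zero with $t$. Deforming $\Gamma$ to $i\R^d$ shows that $\int_\Gamma k_t\,dw=1$.

Call $(\nu,\eps)$ admissible for $z\in\E(\Omega)$ if $\Re z\cdot\nu-h_K(\nu)>|\Im z|+\eps$. Such pairs exist. For an admissible pair, $z+\Gamma$ lies in one of the regions of Lemma \ref{LemHol}. We can therefore define
\begin{equation}\label{wick}
U(-t,z)=\int_\Gamma k_t(w)f(z+w)\,dw,\qquad t>0 .
\end{equation}
The function $\nu\mapsto\Re z\cdot\nu-h_K(\nu)$ is concave and positively homogeneous. So two admissible unit vectors are joined by their normalized convex combinations, along which this function stays above the smaller of its two end values. The integrand in \eqref{wick} is a closed form which decays exponentially. By Stokes' theorem, \eqref{wick} does not depend on the admissible pair, and so it is holomorphic on $\E(\Omega)$. Since $\partial_tk_t=-\Delta_wk_t$, integration by parts shows that $U$ solves the heat equation. The properties of $k_t$ give $U(t)\to f$ locally uniformly in $\E(\Omega)$. We set $U(0)=f$.

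\emph{Step 2: a bound with a loss.} Let now $\Omega$ be concave. For $x$ with $\delta=\delta(x)>3\eps$, take $\nu=\nu(x)$ in \eqref{wick} and put $x_\sigma=x+2\sigma\nu$. Then $\delta(x_\sigma)=\delta+2\sigma$ and $\sqrt2|x+w-x_\sigma|\le2\sigma+2\eps$. By Lemma \ref{LemQ},
$$
Q_f(x+w,\delta-2\eps)\le(3+2\sigma/\eps)^{3/2}Q_f(x_\sigma,\delta(x_\sigma)).
$$
For fixed $\sigma$, the map $x\mapsto x_\sigma$ is injective with Jacobian at least $1$, and $a(x)\lesssim(1+\sigma)^da(x_\sigma)$. Also, $|k_t(w)|$ does not depend on $\nu$. Minkowski's inequality and \eqref{kernel} now show that $N_{3\eps}(U(t))$ is bounded on $[-T,0]$, for every $\eps>0$.

The binomial formula gives $c_{n+1}(r+\eps)^{2n+3}\ge c_nr^{2n+1}\eps^2$, whence $N_{2\eps}(\nabla F)\le\eps^{-1}N_\eps(F)$ for any $F$. So $N_\eps(\nabla U(t))$ and $N_\eps(\partial_tU(t))$ are also bounded on $[-T,0]$, for every $\eps>0$.

\emph{Step 3: removing the loss.} By Step 2, Lemma \ref{LemE} applies to $U$ on $\Omega_\eps$, and $E_M$ is continuous up to $t=0$. The quantity $\int w_M|\nabla^{M+1}U|^2$ is the $M$-th term of the convergent series $N_\eps(\nabla U)^2$, so it tends to zero boundedly as $M\to\infty$. Multiply \eqref{energy} by $e^{t\sup|V|}$, integrate over $[-T,0]$ and let $M\to\infty$. This yields
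$$
N_\eps(U(-T))^2+\int_{-T}^0\int_{\partial\Omega_\eps}a|U|^2\le e^{T\sup|V|}N(f)^2 .
$$
In particular $U$ is locally square integrable up to the boundary. Along a sequence $\eps\to0$, the traces $U(t,p+\eps\nu(p))$, $p\in\partial\Omega$, converge weakly on every bounded time interval to a function $g$, and \eqref{back} follows.

Finally, let $\phi\in\mathcal C_c^\infty((-\infty,0)\times\overline\Omega)$ vanish on $\partial\Omega$, so that $\phi/\delta$ is smooth up to the boundary. Apply Green's formula on $\Omega_\eps$ to $U$ and $(\delta-\eps)\phi/\delta$, and let $\eps\to0$. We obtain $\iint U(\partial_t+\Delta)\phi=-\iint g\,\partial_\nu\phi$, which says that $U$ has boundary values $g$.
\end{proof}

The next lemma shows that the decay of a state limits how long ago the control can have started.

\begin{lem}\label{LemDecay}
Let $\Omega$ be concave, and let $U$ solve the heat equation on $[-T,0]\times\Omega$ with $N(U(t))$ bounded. If $0<\tau<T$ and $|U(0,x)|\lesssim e^{-\delta(x)^2/4\tau}$ for large $\delta(x)$, then $U(t)=0$ for $-T\le t\le-\tau$.
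\end{lem}

\begin{proof}
Choose coordinates $(x_1,x')$ such that $\delta(x)\ge x_1+R$ for $x_1\ge0$, with $R$ large. Let $\chi(t,x')$ solve $\partial_t\chi=-\Delta_{x'}\chi$ and have Fourier transform in $\mathcal C_c^\infty$. Put $v(t,z)=\int U(t,z,x')\chi(t,x')\,dx'$. By Lemma \ref{LemHol}, $v$ is holomorphic in $z$ near the closed sector $\overline S$, where it has polynomial growth uniformly in $t$. It satisfies $\partial_tv=\partial_z^2v$, and $|v(0,s)|\lesssim e^{-s^2/4\tau}$ for $s\ge0$. The Phragm\'en-Lindel\"of theorem, applied in the two halves of $S$, gives an integer $j$ such that
$$
|v(0,z)|\lesssim(1+|z|)^je^{-\Re z^2/4\tau},\qquad z\in S .
$$
Take $k_t$ and $\Gamma$ as above, with $d=1$ and $\nu=\eps=1$. Let $s>1$ and $\tau<t\le T$. Integration by parts shows that $\int_\Gamma k_r(w)v(r-t,s+w)\,dw$ does not depend on $r\in(0,t]$. Hence
$$
v(-t,s)=\int_\Gamma k_t(w)v(0,s+w)\,dw .
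$$
Up to a polynomial factor, the integrand is at most
$$
\exp\Big(-\Big(\frac1{4\tau}-\frac1{4t}\Big)\Re w^2-\frac{s\Re w}{2\tau}\Big).
$$
On $\Gamma+\rho$, where $\rho\ge0$, we have $\Re w^2=\rho^2+2(\rho-1)\sigma$ and $\Re w=\rho+\sigma$. We may therefore replace $\Gamma$ by $\Gamma+\rho$, and letting $\rho\to\infty$ gives $v(-t,s)=0$. As $\chi$ is arbitrary, $U(-t)$ vanishes on an open set, and hence everywhere by analyticity. The case $t=\tau$ follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmExt}]
For $g\in\mathcal C_c^\infty(\Sigma_T)$, identity \eqref{energy} with $\eps=0$ and Gronwall's lemma give
\begin{equation}\label{forward}
N(u(t))^2\le e^{T\sup|V|}\|g\|^2_{L^2(\Sigma_T)},\qquad0\le t\le T .
\end{equation}
This extends to all $g\in L^2(\Sigma_T)$ by density and Fatou's lemma. The decay in \eqref{decay} follows from (P) and the Cauchy-Schwarz inequality.

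Conversely, assume \eqref{decay}, and let $U$ and $g$ be given by Proposition \ref{PropBack}. Lemma \ref{LemDecay} applies with every $\tau>T$, so $U(t)=0$ for $t\le-T$. Moreover $\iint|U|^2(1+\delta)^{-d}<\infty$, and solutions by transposition are unique in this class. So $U(\cdot-T)$ is the solution of \eqref{HE} with control $g(\cdot-T)$, and $f\in\Rch_T(\Omega)$.

If a control produces the final state $0$, then \eqref{forward} and Lemma \ref{LemDecay}, with $\tau$ arbitrarily small, show that $u=0$ and hence $g=0$. This proves uniqueness. The comparison of norms is given by \eqref{back} and \eqref{forward}. It is an equality when $V=0$. This is the case for a half-space, and outside a ball of $\R^3$ centered at $0$, where $a$ is a multiple of $1/|x|$.
\end{proof}

We end this section by showing that convexity of the complement cannot be dropped. By a \emph{final value} on $\Omega$ we mean the locally uniform limit, as $t\to0$, of a solution of the heat equation on $(-1,0)\times\Omega$. No boundary condition is imposed.

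\begin{prop}\label{PropIff}
Let $\Omega$ be a nonempty open set whose complement $K$ has an interior point, and define $N$ by \eqref{N} with $a=1$. Every $f\in\mathcal C^\infty(\Omega)$ with $N(f)<\infty$ is a final value if and only if $K$ is convex.
\end{prop}

\begin{proof}
Sufficiency is contained in Proposition \ref{PropBack}. Conversely, suppose that every such $f$ is a final value. Final values extend holomorphically to $\E(\Omega)$, by (N) and the inclusion of \cite{SW} applied to real balls with closure in $\Omega$. The closed graph theorem then gives $|f(z)|\le C_zN(f)$ for each $z\in\E(\Omega)$.

If $K$ is not convex, there is a point $c=sp+(1-s)q$ of $\Omega$ with $p,q\in K$ and $0<s<1$. Since
$$
\delta(x)^2\le s|x-p|^2+(1-s)|x-q|^2=|x-c|^2+s(1-s)|p-q|^2,
$$
the number $L=\sup_x(\delta(x)^2-|x-c|^2)$ is finite, and it is positive because $c\in\Omega$. Let $K$ contain the real ball of center $p_0$ and radius $r_0$. For $\lambda\ge1$ put
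$$
f_\lambda(z)=e^{-(z-p_0)^2-\lambda(z-c)^2}.
$$
Parseval's formula on complex spheres gives, for every entire function $F$,
$$
Q_F(x,r)\lesssim(1+r/\eps)^d\sup_{B(x,(r+\eps)/\sqrt2)}|F|^2 .
$$
On $B(x,\rho/\sqrt2)$ we have $2\Re(z-c)^2\ge|x-c|^2-\rho^2$, and the same holds with $p_0$ in place of $c$. Take $r=\delta(x)$ and $\eps=1/(\lambda(1+r))$, and use $|x-p_0|\ge\delta(x)+r_0$. We find
$$
Q_{f_\lambda}(x,\delta(x))\lesssim\lambda^de^{\lambda L}(1+\delta(x))^{2d}e^{-r_0|x-p_0|},
$$
so that $N(f_\lambda)\lesssim\lambda^{d/2}e^{\lambda L/2}$. But the supremum of $-\Re(z-c)^2$ over $\E(\Omega)$ equals $L$. Choosing $z\in\E(\Omega)$ with $-\Re(z-c)^2>L/2$ and letting $\lambda\to\infty$ gives a contradiction.
\end{proof}

\section{The case of bounded domains}\label{S3}

By Proposition \ref{PropIff}, the (AHS) series never characterizes the reachable states of a bounded domain. A finite sum of (AHS) spaces does, for a large class of domains. For an interval, the next statement is Orsoni's theorem \cite{O}.

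\begin{thm}\label{ThmSum}
Let $\Omega=\Omega^1\cap\dots\cap\Omega^J$ be a bounded Lipschitz domain, where each $\Omega^j$ is concave. Then, with equivalent norms,
$$
\Rch(\Omega)=\A(\Omega^1)|_\Omega+\dots+\A(\Omega^J)|_\Omega .
$$
\end{thm}

\begin{proof}
Write $f\in\Rch(\Omega)$ as a potential with density $\psi$, as in (P). Split $\partial\Omega$ into disjoint Borel sets, the $j$-th of which is contained in $\partial\Omega^j$, and split $\psi$ accordingly. By (P) and Theorem \ref{ThmExt}, the $j$-th potential belongs at time $1$ to $\Rch_1(\Omega^j)\subset\A(\Omega^j)$.

Conversely, let $f\in\A(\Omega^j)$, and let $U$ and $g$ be given by Proposition \ref{PropBack}. Let $u$ be the solution in $(-1,0)\times\Omega^j$ with initial value $0$ and control $g$. By (R), $u(0)|_\Omega\in\Rch(\Omega)$. The difference $U-u$ has zero lateral boundary values, so parabolic regularity makes it smooth on $[-1/2,0]\times\overline{\Omega^j}$. By (N), $(f-u(0))|_\Omega\in\Rch(\Omega)$. The equivalence of the norms follows from the closed graph theorem.
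\end{proof}

We now turn to a condition of holomorphic extension which is valid on every bounded convex domain. Recall that reachable states extend to $\E_1(\Omega)$. Up to a factor depending only on the dimension, extension to a domain of this shape is also sufficient.

\begin{thm}\label{ThmHol}
Let $\Omega\subset\R^d$ be a bounded open convex set and let $\Lambda=9\sqrt{d+1}$. Every function holomorphic in a neighborhood of the closure of $\E_\Lambda(\Omega)$ belongs to $\Rch(\Omega)$.
\end{thm}

\begin{proof}
Let $e_\zeta(x)=e^{\zeta\cdot x}$, where $\zeta=\eta+i\xi$, and let $h$ be the support function of $\Omega$. Apply the theorem of \cite{SW} to a real ball containing $\overline\Omega$, and then (N) and the closed graph theorem. This shows that restriction is bounded from $H^\infty(B(0,A))$ to $\Rch(\Omega)$ for some $A$. Hence $\zeta\mapsto e_\zeta$ is an entire function of exponential type with values in $\Rch(\Omega)$. Applying (N) to $e^{t\zeta^2}e_\zeta$, $-1\le t\le0$, gives
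\begin{equation}\label{good}
\|e_\zeta\|_{\Rch(\Omega)}\lesssim e^{h(\eta)}\qquad\text{when }|\eta|\ge|\xi| .
\end{equation}
We will reach the other values of $\zeta$ by the maximum principle.

\emph{Step 1.} We claim that
\begin{equation}\label{two}
\|e_\zeta\|_{\Rch(\Omega)}\lesssim e^{h(v_1)+h(v_2)}\qquad\text{when }\eta=v_1+v_2,\quad|\eta|\le|\xi|,\quad|v_1|,|v_2|\ge4|\xi| .
\end{equation}
On the strip $|\Im\tau|\le\pi/3$ put
$$
z_1=\tfrac2{\sqrt3}\cosh(\tau+\tfrac{i\pi}6),\qquad z_2=\tfrac2{\sqrt3}\cosh(\tau-\tfrac{i\pi}6),\qquad\zeta(\tau)=i\xi+z_1v_1+z_2v_2,
$$
so that $z_1(0)=z_2(0)=1$ and $\zeta(0)=\zeta$. For $\tau=s+i\pi/3$ we have $\Re z_1=0$ and $\Re z_2=\cosh s$. Thus $\Re\zeta(\tau)=v_2\cosh s$, while
$$
|\Im\zeta(\tau)|=\Big|\xi+\frac{\sinh s}{\sqrt3}(2\eta-v_2)\Big|\le|v_2|\Big(\frac14+\frac{\sqrt3}2|\sinh s|\Big)\le|v_2|\cosh s .
$$
On the lower side of the strip the roles of $v_1$ and $v_2$ are exchanged. By \eqref{good}, the function $e^{-z_1h(v_1)-z_2h(v_2)}e_{\zeta(\tau)}$ is bounded in $\Rch(\Omega)$ on both sides, by a constant depending only on $\Omega$. Its norm in the strip is $O(\exp(Ce^{|\Re\tau|}))$, and the width of the strip is less than $\pi$. So the Phragm\'en-Lindel\"of theorem gives \eqref{two}.

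\emph{Step 2.} The closure $L$ of $\E_\Lambda(\Omega)$ is convex, since $\delta$ is concave on $\Omega$. Its support function is
$$
H(\zeta)=\max_{z\in L}\Re(\zeta\cdot z)=\max_{x\in\overline\Omega}\big(x\cdot\eta+\Lambda|\xi|\delta(x)\big).
$$
We claim that $\|e_\zeta\|_{\Rch(\Omega)}\lesssim e^{H(\zeta)}$ for all $\zeta$. By \eqref{good} we may assume $|\eta|<|\xi|$.

The concave function $\tilde\delta(x)=\min_{|\theta|=1}(h(\theta)-x\cdot\theta)$ equals $\delta$ on $\overline\Omega$ and $-\dist(x,\Omega)$ outside. Hence $x\cdot\eta+\Lambda|\xi|\tilde\delta(x)$ attains its maximum over $\R^d$ at a point $x^*\in\overline\Omega$. The optimality condition at $x^*$ and Carath\'eodory's theorem give unit vectors $\theta_0,\dots,\theta_d$ with $h(\theta_j)-x^*\cdot\theta_j=\delta(x^*)$, and weights $t_j\ge0$ of sum $1$, such that
$$
\eta=\Lambda|\xi|\sum_jt_j\theta_j,\qquad\text{and therefore}\qquad H(\zeta)=\Lambda|\xi|\sum_jt_jh(\theta_j).
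$$
Averaging over all choices of signs, we find one for which $|\sum\pm t_j\theta_j|^2\ge\sum t_j^2\ge1/(d+1)$. Let $v_1$ and $v_2$ be the sums of the vectors $\Lambda|\xi|t_j\theta_j$ carrying the signs $+$ and $-$ respectively. Then $v_1+v_2=\eta$ and $|v_1-v_2|\ge9|\xi|$, so $|v_1|,|v_2|\ge4|\xi|$. As $h(v_1)+h(v_2)\le H(\zeta)$, the claim follows from \eqref{two}.

\emph{Step 3.} Each $\ell\in\Rch(\Omega)^*$ defines an analytic functional with $|\ell(e_\zeta)|\lesssim e^{H(\zeta)}$. By the Ehrenpreis-Martineau theorem \cite[Theorem 4.5.3]{H}, this functional is carried by $L$. This means that $|\ell(f)|\le C_{\ell,O}\sup_O|f|$ for every neighborhood $O$ of $L$ and every entire function $f$. By uniform boundedness, $\|f\|_{\Rch(\Omega)}\le C_O\sup_O|f|$. Finally, a function holomorphic near the convex set $L$ is a uniform limit of polynomials on some neighborhood of $L$, so it belongs to $\Rch(\Omega)$.
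\end{proof}

\section{Recovering the norm from the support function}\label{S4}

We come to the main result, which we recall. The measure $\mu$ is defined in \eqref{mu}, and $(P_k)$ are its orthonormal polynomials.

\begin{thm}\label{ThmMain}
Let $\Omega$ be a bounded convex polytope or an ovaloid, with $0\in\Omega$. Then $\Rch(\Omega)$ is the space of the functions $f(x)=\int e^{\zeta\cdot x}F(\zeta)\,d\mu(\zeta)$ with $F\in L^2(\mu)$. A real analytic function $f$ on $\Omega$ belongs to it if and only if $\sum_k|P_k(\partial)f(0)|^2<\infty$, and then
$$
\|f\|_{\Rch(\Omega)}^2\simeq\min\|F\|_{L^2(\mu)}^2=\sum_k|P_k(\partial)f(0)|^2 .
$$
\end{thm}

\begin{proof}
\emph{Step 1: reduction to an estimate for polynomials.} For a polynomial $P$, put $\ell_P(f)=P(\partial)f(0)$. Let $X$ be a Hilbert space of real analytic functions on $\Omega$ on which every $\ell_P$ is continuous. By the identity theorem, these functionals are dense in $X^*$. Suppose that a real analytic function $f$ satisfies $|\ell_P(f)|\le C\|\ell_P\|_{X^*}$ for all $P$. The Riesz representation theorem then gives an element of $X$ with the same Taylor series as $f$, and this element must be $f$. So these inequalities characterize the elements of $X$, and the best constant $C$ is $\|f\|_X$.

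This applies to $X=\Rch(\Omega)$, by (P). It also applies to the space $X_\mu$ of the integrals $\int e^{\zeta\cdot x}F\,d\mu$, normed by $\min\|F\|_{L^2(\mu)}$. Indeed, for $\zeta=\jap\theta+i\xi$ and $x\in\Omega$,
$$
\Re\big(\zeta\cdot(x+iy)\big)\le\jap\big(h(\theta)-\delta(x)+|y|\big),
$$
so these integrals are holomorphic in $\E(\Omega)$. On $X_\mu$ we have $\ell_P(f)=\int PF\,d\mu$, and the norm of $\ell_P$ is $\|P\|_{L^2(\mu)}$. This is nonzero for $P\ne0$, because $\xi\mapsto\jap\theta+i\xi$ is tangent to $i\R^d$ at $\xi=0$. Expanding $P$ in the basis $(P_k)$, we see that $X_\mu$ is characterized by the convergence of $\sum_k|P_k(\partial)f(0)|^2$, and that this sum equals $\|f\|_{X_\mu}^2$.

Write $\|P\|_*$ for the norm of $\ell_P$ on $\Rch(\Omega)$. It remains to prove that
\begin{equation}\label{goal}
\|P\|_*\simeq\|P\|_{L^2(\mu)} .
\end{equation}

\emph{Step 2: the norm $\|P\|_*$.} Let $\varphi(t,x)=\ell_P\big(G_t(x-\cdot)\big)$. This is a solution of the heat equation which, away from $x=0$, vanishes to infinite order at $t=0$. Let $\Omega'$ be either $\Omega$ or a half-space containing it. For $\psi\in L^2((0,1)\times\partial\Omega';\C^d)$, the function
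$$
f(y)=\int_0^1\int_{\partial\Omega'}\nabla G_t(x-y)\cdot\psi(t,x)\,dx\,dt\qquad\text{satisfies}\qquad\ell_P(f)=\int_0^1\int_{\partial\Omega'}\nabla\varphi\cdot\psi .
$$
By (P) and (R), $\|f\|_{\Rch(\Omega)}\lesssim\|\psi\|$. When $\Omega'=\Omega$, every $f\in\Rch(\Omega)$ is obtained in this way, with $\|\psi\|\lesssim\|f\|_{\Rch(\Omega)}$. Hence
\begin{equation}\label{dual}
\int_0^1\int_{\partial\Omega'}|\nabla\varphi|^2\lesssim\|P\|_*^2\lesssim\int_0^1\int_{\partial\Omega}|\nabla\varphi|^2 .
\end{equation}
For large times, apply (N) to the solution $(s,y)\mapsto\partial^\alpha G_s(x-y)$ on $[t-1/2,t]\times\overline\Omega$. For every $j$ this gives
\begin{equation}\label{tail}
|\nabla^j\varphi(t,x)|\le C_j\|P\|_*\,e^{-|x|^2/16t},\qquad t\ge1,\ x\in\R^d .
\end{equation}

\emph{Step 3: Parseval's formula on a hyperplane.} Fix a unit vector $\theta$, and let $s=1+i\omega$. For $\xi'\in\theta^\perp$ put $\kappa=\sqrt{s+|\xi'|^2}$, with $\Re\kappa>0$, and $\zeta=\kappa\theta+i\xi'$. Taking the Fourier transform along $\theta^\perp$ of the fundamental solution of $s-\Delta$, we get for $(x-y)\cdot\theta>0$
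$$
\int_0^\infty e^{-st}G_t(x-y)\,dt=(2\pi)^{1-d}\int_{\theta^\perp}e^{\zeta\cdot(y-x)}\frac{d\xi'}{2\kappa}.
$$
Applying $\ell_P$ in the variable $y$ replaces $e^{\zeta\cdot y}$ by $P(\zeta)$.

Now set $\xi=\xi'+(\Im\kappa)\theta$. The real part of $\kappa^2=s+|\xi'|^2$ gives $\Re\kappa=\jap$, so $\zeta=\jap\theta+i\xi$. The imaginary part gives $\omega=2\jap\,\xi\cdot\theta$. Hence $(\omega,\xi')\mapsto\xi$ is a bijection onto $\R^d$, and $d\omega\,d\xi'=2|\kappa|^2\jap^{-1}d\xi$. By Parseval's formula in $t$ and along $\theta^\perp$, for $r>0$,
\begin{equation}\label{parseval}
\int_0^\infty e^{-2t}\int_{x\cdot\theta=r}|\nabla^j\varphi|^2=\frac1{2(2\pi)^d}\int_{\R^d}|P(\zeta)|^2\,\frac{|\zeta|^{2j}}{\jap}\,e^{-2r\jap}\,d\xi .
\end{equation}
Note that $|\zeta|^2=1+2|\xi|^2\simeq\jap^2$.

\emph{Step 4: polytopes.} Take $j=1$ and $r=h(\theta)$ in \eqref{parseval}, and sum over the normals of the facets. This gives
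$$
\|P\|_{L^2(\mu)}^2\simeq\sum_{\Pi}\int_0^\infty e^{-2t}\int_\Pi|\nabla\varphi|^2,
$$
where $\Pi$ runs through the hyperplanes of the facets. These hyperplanes cover $\partial\Omega$, so the sum is $\gtrsim\|P\|_*^2$ by the second inequality in \eqref{dual}. It is $\lesssim\|P\|_*^2$ by the first inequality in \eqref{dual} and by \eqref{tail}. This proves \eqref{goal}.

\emph{Step 5: ovaloids.} Let $\Omega^e=\R^d\setminus\overline\Omega$, which is a concave domain. Write $\rho=\dist(\cdot,\Omega)$, and let $w_n=c_n\rho^{2n+1}a$ be the weights of Section \ref{S2} for $\Omega^e$. Put $\beta=3(d+1)/2$, and integrate \eqref{parseval} against $(r-h(\theta))_+^\beta\,dr\,dm(\theta)$. We obtain
\begin{equation}\label{avg}
\int_0^\infty e^{-2t}\int_{\Omega^e}W|\nabla^j\varphi|^2\simeq\int_{\Sph^{d-1}}\int_{\R^d}|P(\zeta)|^2\jap^{2j-2-\beta}e^{-2\jap h(\theta)}\,d\xi\,dm(\theta),
\end{equation}
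where $W(x)=\int_{\Sph^{d-1}}(x\cdot\theta-h(\theta))_+^\beta\,dm(\theta)$.

The point is that $W$ is comparable to one of the (AHS) weights. Write $x=p+\rho\nu$, with $p\in\partial\Omega$ and $\nu$ the outer normal at $p$. The ovaloid lies between two balls tangent at $p$, whose radii do not depend on $p$. Thus $h(\theta)-p\cdot\theta\simeq1-\nu\cdot\theta$, and
$$
\rho-\big(x\cdot\theta-h(\theta)\big)\simeq(1+\rho)|\theta-\nu|^2 .
$$
It follows that
$$
W\simeq\rho^\beta\Big(\frac\rho{1+\rho}\Big)^{(d-1)/2}=\rho^{2d+1}(1+\rho)^{(1-d)/2}\simeq w_d .
$$
For $j=d+2$, the exponent $2j-2-\beta$ in \eqref{avg} equals $\gamma=(d+1)/2$, and for $j=d+1$ it is smaller. Therefore
\begin{equation}\label{LP}
\int_0^\infty e^{-2t}\int_{\Omega^e}w_d|\nabla^{d+1}\varphi|^2\lesssim\|P\|_{L^2(\mu)}^2\simeq\int_0^\infty e^{-2t}\int_{\Omega^e}w_d|\nabla^{d+2}\varphi|^2 .
\end{equation}

Now apply Lemma \ref{LemE} in $\Omega^e$, with $\eps=0$ and $M=d$, to the components of $\nabla\varphi$. With $E=\sum_{n\le d}\int_{\Omega^e}w_n|\nabla^{n+1}\varphi|^2$, we have $E(0)=0$ and
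\begin{equation}\label{last}
\Big|\frac{dE}{dt}+2\int_{\Omega^e}w_d|\nabla^{d+2}\varphi|^2-\int_{\partial\Omega}|\nabla\varphi|^2\Big|\lesssim E .
\end{equation}
By Gronwall's lemma and \eqref{dual},
$$
\int_0^1\int_{\Omega^e}w_d|\nabla^{d+2}\varphi|^2\lesssim\int_0^1\int_{\partial\Omega}|\nabla\varphi|^2\lesssim\|P\|_*^2 .
$$
The times $t\ge1$ are handled by \eqref{tail}. With \eqref{LP}, this shows that $\|P\|_{L^2(\mu)}\lesssim\|P\|_*$.

For the reverse inequality we use Hardy's inequality on the normal rays. In normal coordinates, $dx=a^{-2}d\rho\,dp$ and $1/a$ increases with $\rho$. So $(2n+2)\rho^{2n+1}/a\le\partial_\rho(\rho^{2n+2}/a)$. For a rapidly decreasing function $v$, an integration by parts and the Cauchy-Schwarz inequality then give
$$
\int_{\Omega^e}w_n|v|^2\le C_n\int_{\Omega^e}w_{n+1}|\nabla v|^2 .
$$
Consequently $E\lesssim\int_{\Omega^e}w_d|\nabla^{d+1}\varphi|^2$. Multiply \eqref{last} by $e^{-2t}$ and integrate over $(0,\infty)$; by \eqref{tail} there is no boundary term at infinity. Using \eqref{dual} and \eqref{LP}, we conclude that
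$$
\|P\|_*^2\lesssim\int_0^\infty e^{-2t}\int_{\partial\Omega}|\nabla\varphi|^2\lesssim\int_0^\infty e^{-2t}\int_{\Omega^e}w_d\big(|\nabla^{d+1}\varphi|^2+|\nabla^{d+2}\varphi|^2\big)\lesssim\|P\|_{L^2(\mu)}^2 .
$$
This proves \eqref{goal}, and the theorem.
\end{proof}

\end{document}
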